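\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\e}{\epsilon}
\newcommand{\as}{\alpha_s}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\nb}{{\bar n}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\trc}{\operatorname{tr}_{\mathrm{col}}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Local infrared subtraction in colour space\\ at any perturbative order}
\author{Claude}
\date{Autonomous unpublished manuscript}

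\begin{document}
\maketitle

\begin{abstract}
We construct a local subtraction scheme for the production of any number of massless jets from a colourless initial state, valid in full colour and at every order in the strong coupling. The subtraction terms are generated by inverting two operators, which insert soft and collinear partons. Assuming soft and collinear factorization with uniformly power-suppressed corrections, we prove that the contribution of each parton multiplicity is free of poles and absolutely integrable in four dimensions. No phase-space sectors or azimuthal averages are needed. All counterterms, including the iterated ones, integrate to products of inclusive jet functions and threshold soft functions. Published results determine these for any multiplicity at NNLO and for two jets at N$^3$LO. For more jets at N$^3$LO, the only integrated quantity left to evaluate is the finite non-dipole part of the three-loop soft function.
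\end{abstract}

\section{Introduction}\label{sec:intro}

Jet observables in electron-positron annihilation and in decays of colourless particles are among the cleanest probes of Quantum Chromodynamics (QCD). Their interpretation depends on the order to which they can be computed in the strong coupling $\as$. Beyond leading order, real and virtual corrections are separately infrared divergent. A subtraction scheme redistributes the divergences, so that each parton multiplicity can be integrated numerically.

At next-to-leading order (NLO) the problem was solved in general in~\cite{FKS,CS}. Many methods exist at NNLO~\cite{antenna,Czakon,colorful,nested}, and process-independent formulations are now available for massless partons~\cite{LASS,GGM,nestedgen}. At N$^3$LO, local subtraction has been carried out for $e^+e^-\to2$~jets~\cite{twojet}. Its extension to general multiplicity is an open problem~\cite{Marcoli}.

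Our starting point is the colourful antenna subtraction method of Gehrmann, Glover and Marcoli~\cite{GGM}. It describes the virtual poles by operators in colour space, and obtains the real subtraction terms by inserting unresolved partons into them. The method reaches NNLO. The overlap between successive insertions requires dedicated structures, such as the large-angle soft terms. The local cancellation is verified numerically, and holds after an azimuthal average. Generalised antenna functions~\cite{genant} have since simplified the overlap terms, and have been applied to four-jet production at NNLO~\cite{fourjet}.

In this paper we take the idea of insertion operators in colour space to arbitrary order, for colourless initial states. We construct a soft insertion operator $\cG$, a collinear insertion operator $\cK$ and a colour operator $\bI$ such that
\begin{equation}\label{intro}
\sigma=\Big\langle\,\cK^{-1}\,\trc\big[\bI\,\cG^{-1}U\big]\Big\rangle .
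\end{equation}
Here $U$ collects the finite remainders of the squared amplitudes, weighted by the observable. The brackets denote a sum over multiplicities of four-dimensional integrals. We prove, for any order and any number of jets, that each integral converges absolutely. The operator $\bI$ is a product of standard jet and soft functions, and no strongly ordered counterterm has to be integrated. To our knowledge, this is the first amplitude-based subtraction scheme for general multiplicity beyond NNLO in which the mappings and counterterms are fully specified and the cancellation is demonstrated.

The closest earlier work is that of Magnea et al.~\cite{Magnea1,Magnea2}. They define candidate counterterms at any order through radiative soft and jet functions, study their strongly ordered limits, and count $2^{k+1}-2-k$ counterterms at N$^k$LO. Beyond NNLO, they leave open the construction of mutually consistent mappings and the integration of the mapped terms. These are the steps supplied here. That subtraction amounts to inverting an infrared-sensitive operator on density matrices was proposed by Nagy and Soper~\cite{NagySoper}; see also~\cite{Platzer}. Recursive subtractions are well known for virtual amplitudes~\cite{Collins,Ma}, and a forest structure for real radiation was proposed in~\cite{Herzog}. Local Unitarity~\cite{LU} obtains an all-order cancellation by a different route, working with loop integrands.

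Several of our tools also have precedents. We remove soft singularities before collinear ones, as in~\cite{FKS,nested}. We release momentum conservation as in \textsc{Rambo}~\cite{Rambo}, which addresses the consistency of iterated mappings discussed in~\cite{mappings}. We align a parent parton with one of its daughters, in a smooth analogue of the winner-take-all axis~\cite{WTA}.

Like other amplitude-based schemes, ours takes the factorization properties of QCD as input. We state the form we need in Section~\ref{sec:assume}, and do not derive it from Feynman diagrams. Unlike~\cite{GGM}, we do not treat incoming partons, and we report no numerical results.

Section~\ref{sec:basics} fixes the notation, and Section~\ref{sec:int} introduces the operator $\bI$. Sections~\ref{sec:NLO} and~\ref{sec:all} describe the subtraction at NLO and at any order. The local cancellation is proved in Section~\ref{sec:proof}, with two geometric estimates deferred to the appendix. We conclude in Section~\ref{sec:conc}.

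\section{Basic ingredients}\label{sec:basics}

\subsection{Density matrices in colour space}

We work in $d=4-2\e$ dimensions. A parton $a$ has a flavour and a momentum $q_a=E_a(1,\vec n_a)$, and $\theta_{ab}$ is the angle between two partons. For a set of partons $M$, we write $E_M$ and $q_M$ for the total energy and momentum. Juxtaposed labels, such as $hs$, denote the union of disjoint sets.

A \emph{tower} $X$ assigns to each set $M$ a matrix $X_M$ in colour and spin space, given as a power series in $\as$. Its integral is
\begin{equation}\label{bracket}
\langle X\rangle=\int_M\tr X_M,\qquad
\int_M\equiv\sum_m\frac1{m!}\sum_{\text{flavours}}\int\prod_{a=1}^m[\dd q_a],\qquad
[\dd q]=\frac{E^{d-3}\dd E\,\dd\Omega}{2(2\pi)^{d-1}} .
\end{equation}
There is no momentum-conserving delta function in this definition. We write $\trc$ for the trace over colour only.

The partons are created by a local colour-singlet operator, such as the electromagnetic current, which supplies the momentum $q_M$. The ultraviolet-renormalized amplitudes define the tower $\mathring W_M=|\mathcal A_M\rangle\langle\mathcal A_M|$. A ring marks amplitudes and kernels from which the infrared poles have not been removed.

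\subsection{Unconstrained phase space}

Let $F$ be an infrared-safe weight that vanishes for fewer than $n$ partons, and let $\sigma$ be the corresponding cross section at centre-of-mass energy $Q$. For any other total momentum $q$, we evaluate $F$ after boosting the event to its rest frame and rescaling it to energy $Q$. The polarization of the source is fixed in that frame.

The resulting cross section is finite~\cite{KLN}. By dimensional analysis, it has through N$^k$LO the form
\begin{equation}
\sigma(q)=\Big(\frac{q^2}{Q^2}\Big)^{\nu}\sum_{l=0}^k\sigma_l\ln^l\frac{q^2}{Q^2},\qquad\sigma_0=\sigma ,
\end{equation}
where $\nu$ is fixed by the dimension of the source. We choose a smooth function $w$ of $q^0$ and $q^2$, with compact support inside the forward light cone, such that
\begin{equation}\label{moments}
\int\frac{\dd^4q}{(2\pi)^4}\,w(q)\Big(\frac{q^2}{Q^2}\Big)^{\nu}\ln^l\frac{q^2}{Q^2}=\delta_{l0},\qquad l=0,\dots,k .
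\end{equation}
These are finitely many independent linear conditions, so $w$ exists. Integrating $\sigma(q)$ against $w$ removes momentum conservation:
\begin{equation}\label{unfold}
\sigma=\lim_{\e\to0}\langle\mathring U\rangle,\qquad \mathring U_M=w(q_M)\,F_M\,\mathring W_M .
\end{equation}
At the price of four more integration variables, partons can now be removed or merged without any recoil on the others.

\subsection{Soft and collinear kernels}

Let $\bY_{s|h}$ be the all-order soft current, namely the amplitude for Wilson lines along the partons in $h$ to produce the partons in $s$. It equals the identity for $s=\emptyset$, and vanishes unless $s$ has zero net flavour. Let $\Sp_c$ be the all-order amplitude for a parent $p$ to split into the cluster $c$. It equals the identity for a single parton, and vanishes unless $c$ has the net flavour of a quark, antiquark or gluon. The associated kernels are
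\begin{equation}
\mathring\bG_{s|h}X=\bY_{s|h}\,X\,\bY_{s|h}^\dagger,\qquad
\mathring\bP_cX=\Sp_c\,X\,\Sp_c^\dagger .
\end{equation}
All colour and spin indices are kept open.

The splitting amplitude refers to an axis $\vec n$ and to the opposite light-like vector $\nb=(1,-\vec n)$. We use the light-front variables
\begin{equation}
\omega_b=\frac{\nb\cdot q_b}2,\qquad y_b=\frac{q_{b\perp}}{2\omega_b},\qquad
\omega_c=\sum_{b\in c}\omega_b,\qquad z_b=\frac{\omega_b}{\omega_c}.
\end{equation}
The measure is $[\dd q]=N\omega^{d-3}\dd\omega\,\dd^{d-2}y$, with a constant $N$. Moreover,
\begin{gather}
E_b=\omega_b(1+y_b^2),\qquad s_{ab}=2q_a\cdot q_b=4\omega_a\omega_b|y_a-y_b|^2,\label{LF}\\
\frac{q_c^2}{4\omega_c}=\sum_{b\in c}\omega_by_b^2-\frac1{\omega_c}\Big|\sum_{b\in c}\omega_by_b\Big|^2 .\label{mass}
\end{gather}

The amplitude $\Sp_c$ is a matrix element of a parton field attached to a Wilson line along $\nb$, and is therefore defined at arbitrary angles~\cite{FS,RW}. In the light-front spin basis, it depends on the $y_b$ only through their differences. The auxiliary line $\nb$ carries the colour conjugate to that of $p$. We identify operators on the singlet states of $c\nb$ with colour-conserving operators on those states of $c$ that have the total colour of $p$.

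\section{Integrated counterterms in colour space}\label{sec:int}

\subsection{Soft and jet functions}

We fix a parameter $\tau>0$ of order $1/Q$. The threshold soft function in Laplace space is the colour operator
\begin{equation}\label{Sdef}
\bS_h=\int_s e^{-\tau E_s}\,\bY_{s|h}^\dagger\bY_{s|h}.
\end{equation}
The inclusive jet function is the integral of the squared splitting amplitudes at fixed invariant mass~\cite{RW}. Its Laplace transform at the point $\tau/(4\omega)$ is
\begin{equation}\label{Jdef}
J_p(\omega)=\int_c\frac{\delta(\omega-\omega_c)\,\delta^{d-2}\big(\sum_bz_by_b\big)}{N\omega^{d-3}}\,
e^{-\tau q_c^2/4\omega}\,\Sp_c^\dagger\Sp_c .
\end{equation}
This is proportional to the identity in the colour and spin of $p$. As usual, we remove the overlap of the two functions by dividing by the soft function for two back-to-back lines:
\begin{equation}\label{jdef}
j_a=\frac{J_a(E_a)}{\bS_{a\nb}},\qquad j_M=\prod_{a\in M}j_a .
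\end{equation}

\subsection{Finite remainders}

The infrared poles of $|\mathcal A_M\rangle$ are removed by a minimal-subtraction factor $\bZ_M^{-1}$~\cite{BN,GM}. With $\cZ_MX=\bZ_MX\bZ_M^\dagger$, we define
\begin{equation}\label{fin}
W_M=\cZ_M^{-1}\mathring W_M,\qquad
\bG_{s|h}=\cZ_{hs}^{-1}\,\mathring\bG_{s|h}\,\cZ_h,\qquad
\bP_c=\cZ_{c\nb}^{-1}\,\mathring\bP_c\,\cZ_{p\nb},
\end{equation}
and $U=wFW$. These are the finite remainders of the amplitudes and kernels. The only integrated quantity in our scheme is
\begin{equation}\label{Idef}
\bI_M=j_M\,\bZ_M^\dagger\,\bS_M\,\bZ_M .
\end{equation}

In~\eqref{fin} and~\eqref{Idef}, an auxiliary line is treated as a parton of momentum $\nb/\tau$. This choice is immaterial, because rescaling one momentum changes $\bZ_M$ only by a number that does not depend on the other partons~\cite{BN,GM}. For the same reason, $\bG_{s|h}$ is independent of the energies in $h$, and $\bI_{pr}/\bI_{p\nb}$ is independent of the energy of $p$ for any set $r$.

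The finiteness of $\bI_M$ is a consequence of threshold factorization~\cite{Sterman,KOS,BNP}. Let $\phi_a$ be the pole factor of the collinear distribution of parton $a$ at the large moment $\tau E_a$. Threshold factorization states that $\bZ_M^\dagger\bS_M\bZ_M\prod_a\phi_a$ is finite. For two back-to-back partons it also states that $|\bZ_{ab}|^2J_a\phi_b$ is finite. Dividing the latter by $|\bZ_{ab}|^2\bS_{ab}\phi_a\phi_b$ shows that $j_a/\phi_a$ is finite, and hence so is $\bI_M$.

\subsection{Explicit expressions}\label{sec:explicit}

\paragraph{One loop}
We introduce
\begin{equation}
\eta_{ab}=\sin^2\frac{\theta_{ab}}2,\qquad
L=2\ln\frac{\mu\tau e^{\gamma_E}}2,\qquad
\ell_a=\ln\frac{\mu^2\tau e^{\gamma_E}}{4E_a}.
\end{equation}
In units of $\as/2\pi$, the one-loop terms of~\eqref{Sdef} and~\eqref{Jdef} are
\begin{align}
\bS_M^{(1)}&=-\sum_{a<b}\bT_a\cdot\bT_b\,\frac{2e^{\e(L-\gamma_E)}\Gamma(1-\e)}{\e^2}\,
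\eta_{ab}^{-\e}\,{}_2F_1(-\e,-\e;1-\e;1-\eta_{ab}),\\
J_a^{(1)}&=e^{\e\ell_a}\Big(\frac{2C_a}{\e^2}+\frac{\gamma_a}\e\Big)+\kappa_a+\mathcal O(\e).
\end{align}
Here $C_a=\bT_a^2$, $\gamma_q=\frac32C_F$, $\gamma_g=\beta_0=\frac{11}6C_A-\frac13N_f$, and
\begin{equation}
\kappa_q=C_F\Big(\frac72-\frac{\pi^2}3\Big),\qquad
\kappa_g=C_A\Big(\frac{67}{18}-\frac{\pi^2}3\Big)-\frac59N_f .
\end{equation}
By colour conservation and $s_{ab}=4E_aE_b\eta_{ab}$, the one-loop poles of $j_M\bS_M$ are
\begin{equation}
\sum_a\Big(\frac{C_a}{\e^2}+\frac{\gamma_a}\e\Big)+\frac2\e\sum_{a<b}\bT_a\cdot\bT_b\ln\frac{s_{ab}}{\mu^2}.
\end{equation}
This equals $-\bZ_M^{(1)}-\bZ_M^{(1)\dagger}$, as required. With $L_\eta=L-\ln\eta$, we are left with
\begin{align}
\bI_M^{(1)}&=-\sum_{a<b}\bT_a\cdot\bT_b\,D^{(1)}(\eta_{ab})
+\sum_a\Big[C_a\ell_a^2+\gamma_a\ell_a+\kappa_a-C_aD^{(1)}(1)\Big],\label{I1}\\
D^{(1)}(\eta)&=L_\eta^2+2\,\mathrm{Li}_2(1-\eta)+\zeta_2 .\label{D1}
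\end{align}

\paragraph{Two and three loops}
Through three loops, the renormalized soft function for two lines has the form $\exp[C_aD(\eta)]$. We boost to a frame in which the lines are back to back. The vector $(\tau,\vec0)$ then has squared longitudinal part $\tau^2/\eta$ and squared transverse part $\tau^2(1-\eta)/\eta$.

It follows that $C_aD$ is the logarithm of the fully differential soft function of~\cite{LMP,LiZhu}, which is the same for incoming and outgoing lines~\cite{MoultZhu}. In the notation of~\cite{LiZhu}, it is evaluated at $x=1-\eta$ and $\ln(\mu^2/\nu^2)=L_\eta$. The one-loop term given there agrees with~\eqref{D1}. The two-loop term, with the logarithms restored from the evolution equation, reads
\begin{align}
D^{(2)}={}&\frac{\beta_0}3L_\eta^3+\Gamma_1\big(L_\eta^2+2H_2\big)
+\Big[2\beta_0H_2+\Big(\frac{202}{27}-7\zeta_3\Big)C_A-\frac{28}{27}N_f\Big]L_\eta\nonumber\\
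&+2\beta_0(H_3-H_{2,1})-2C_A\big(H_4+H_{2,2}+2H_{3,1}+2H_{2,1,1}\big)\nonumber\\
&+C_A\Big(\frac{607}{81}+\frac{67\zeta_2}{36}-\frac{11\zeta_3}{18}-\frac{15\zeta_4}2\Big)
-N_f\Big(\frac{82}{81}+\frac{5\zeta_2}{18}-\frac{\zeta_3}9\Big).
\end{align}
The harmonic polylogarithms have argument $1-\eta$, and $\Gamma_1=(\frac{67}{18}-\zeta_2)C_A-\frac59N_f$. The three-loop term is also given in~\cite{LiZhu}. The renormalized jet functions $J_a^{\rm ren}$ are known at two~\cite{J2} and three loops~\cite{J3}.

We now define a remainder $\boldsymbol\Delta_M$ by
\begin{equation}\label{Iexp}
\bI_M=\exp\Big\{-\sum_{a<b}\bT_a\cdot\bT_b\,D(\eta_{ab})+\sum_a\big[\ln J_a^{\rm ren}-C_aD(1)\big]+\boldsymbol\Delta_M\Big\}.
\end{equation}
It vanishes at one loop, and through three loops for two partons.

To find $\boldsymbol\Delta_M$ at two loops, note that the weight in~\eqref{Sdef} is a product over the emitted partons. The squared currents of~\cite{CG1,CG2} then show that $\ln\bS_M$ consists of dipoles and of the three-parton term of the one-loop current. To this order $\bZ_M$ is a phase times the exponential of a Hermitian sum of dipoles, so the symmetric product~\eqref{Idef} generates no commutator.

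Hence $\boldsymbol\Delta_M^{(2)}$ is the integral of the three-parton term. It vanishes for fewer than four partons, and has no poles~\cite{tripolepoles}. Its energy integral is $\tau^{4\e}\Gamma(-4\e)$, and its angular integral is evaluated in appendix~H of~\cite{tripole}.

\section{Subtraction at NLO}\label{sec:NLO}

We first illustrate the construction at NLO. The $n$-parton integrand is $\tr[U^{(1)}+\bI^{(1)}U^{(0)}]$. The $(n+1)$-parton integrand is built in two steps. First we subtract the soft limits, by deleting one gluon $g$ at a time:
\begin{equation}\label{VNLO}
\tr V_M=\tr U_M+4\pi\as\sum_{g\in M}e^{-\tau E_g}\sum_{\substack{a,b\in M\setminus g\\ a\ne b}}
\frac{q_a\cdot q_b}{(q_a\cdot q_g)(q_b\cdot q_g)}\tr\big[\bT_a\cdot\bT_b\,U_{M\setminus g}\big].
\end{equation}
Then, for each pair $(a,b)$, we subtract
\begin{equation}\label{KNLO}
\frac{8\pi\as}{s_{ab}}\tr\Big[z_a\,e^{-\tau s_{ab}/4\omega}\,\hat P_{ab}\,f(\omega,\vec n_a)
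-\delta_{bg}\,e^{-\tau E_b}\,2C_a\frac{z_a}{1-z_a}\,f(E_a,\vec n_a)\Big]+(a\leftrightarrow b).
\end{equation}
Here $\hat P_{ab}$ is the spin-dependent splitting function, and $f=\trc U^{(0)}$ is the Born spin matrix as a function of the parent momentum. The variables are $\omega=E_a+E_b\cos^2(\theta_{ab}/2)$ and $z_a=E_a/\omega$.

The parent points exactly along $a$ in the first half of~\eqref{KNLO}, and along $b$ in the second. In the collinear limit the two weights add up to one, and~\eqref{KNLO} reproduces the limit of~\eqref{VNLO}. When $b$ is soft, the two terms in the first half cancel, while the second half is suppressed by its weight and by $F$.

The two terms also cancel when $b$ is opposite to $a$, because $s_{ab}/4\omega\to E_b$ there. This requirement fixes the relation between the exponents in~\eqref{Sdef} and~\eqref{Jdef}.

\section{Subtraction at any order}\label{sec:all}

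\subsection{Soft insertions}

The soft insertion operator is
\begin{equation}\label{Gdef}
(\cG X)_M=\sum_{t\subsetneq M}e^{-\tau E_t}\,\bG_{t|M\setminus t}\,X_{M\setminus t}.
\end{equation}
The term $t=\emptyset$ is the identity, so $\cG$ can be inverted recursively in the number of partons. We define the soft-subtracted tower by
\begin{equation}\label{Sop}
(\cS X)_M=\trc\big[\bI_M\,(\cG^{-1}X)_M\big],\qquad V=\cS U .
\end{equation}
The tower $V$ carries spin indices only.

Let $\mathring\cG=\cZ\cG\cZ^{-1}$ be the operator built from $\mathring\bG$. The measure~\eqref{bracket} is a product, so~\eqref{Sdef} gives $\langle\mathring\cG X\rangle=\langle\bS X\rangle$. Equivalently,
\begin{equation}\label{softint}
\langle\bS\,\mathring\cG^{-1}X\rangle=\langle X\rangle .
\end{equation}
By~\eqref{fin} and~\eqref{Idef}, we have $j^{-1}V=\trc[\bS\,\mathring\cG^{-1}\mathring U]$. Therefore
\begin{equation}\label{Vint}
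\langle j^{-1}V\rangle=\langle\mathring U\rangle .
\end{equation}

\subsection{Collinear insertions}

To match the collinear limits of $V$, we apply the same operation $\cS$ to the splitting kernels. Let $f(p)$ be a spin matrix that depends on a parent momentum, and possibly on other partons. We mark one parton $a$ and take $\vec n=\vec n_a$ as the axis. For a cluster $c$ containing $a$, we set
\begin{equation}\label{Bdef}
B^a_c[f]=z_a\,e^{-\tau q_c^2/4\omega_c}\;\bP_c\Big(\Pi_{p\nb}\,\frac{f(p)}{\bI_{p\nb}}\Big),\qquad p=\omega_c\,(1,\vec n_a),
\end{equation}
where $\Pi_{p\nb}$ projects onto the colour singlet. We set $B_c^a=0$ if $a\notin c$. The collinear counterterm is
\begin{equation}\label{Kdef}
\bK_cf=\sum_{a\in c}\big(\cS B^a[f]\big)_c .
\end{equation}
In this application of $\cS$, the line $\nb$ is included among the emitters in $\cG$ and among the lines in $\bI$. The marked parton is never emitted, since $B^a$ vanishes without it. For a single parton, $\bK_c=1$. For two partons at tree level, we recover~\eqref{KNLO}.

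The collinear insertion operator is a sum over the partitions $\pi$ of $M$ into clusters:
\begin{equation}\label{Kop}
(\cK X)_M=\sum_\pi\bK_\pi X_\pi,\qquad\bK_\pi=\prod_{c\in\pi}\bK_c .
\end{equation}
Here $X_\pi$ has one parent for each cluster, and each $\bK_c$ acts on its own parent. The partition into single partons gives the identity, so $\cK$ is also invertible.

\paragraph{Integration of the collinear counterterm}
We claim that
\begin{equation}\label{Kint}
\int_cj_c^{-1}\tr\bK_cf=\sum_{\text{flavours}}\int[\dd p]\,\tr f(p).
\end{equation}
By~\eqref{jdef} and~\eqref{Idef}, $\bI_{p\nb}=|\bZ_{p\nb}|^2J_p\,j_\nb$. All factors $\bZ$ and $j_\nb$ therefore cancel in~\eqref{Kdef}, leaving
\begin{equation}
j_c^{-1}\bK_cf=\sum_{a\in c}\trc\big[\bS_{c\nb}\,(\mathring\cG^{-1}\mathring B^a)_c\big],\qquad
\mathring B^a_c=z_a\,e^{-\tau q_c^2/4\omega_c}\,\mathring\bP_c\Big(\Pi_{p\nb}\frac{f(p)}{J_p}\Big).
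\end{equation}
At fixed $\vec n_a$ the auxiliary line is fixed, and~\eqref{softint} applies. The left-hand side of~\eqref{Kint} thus equals $\int_c\sum_a\tr\mathring B_c^a$.

Parton $a$ has $y_a=0$ and $\omega_a=E_a$. Its solid angle is that of $p=\omega(1,\vec n)$. We may therefore rewrite the measure exactly as
\begin{equation}
\prod_{b\in c}[\dd q_b]\;\longrightarrow\;[\dd p]\;\prod_{b\in c}[\dd q_b]\;
\frac{\delta(\omega-\omega_c)\,\delta^{d-2}(y_a)}{N\omega^{d-3}} .
\end{equation}
At fixed $p$, the integrand is invariant under a common translation of all the $y_b$. We can thus replace $\delta^{d-2}(y_a)$ by $\delta^{d-2}(\sum_bz_by_b)$, with unit Jacobian. After this step only the weight $z_a$ depends on the marked parton, and $\sum_az_a=1$. The remaining integral is~\eqref{Jdef}, and it cancels the factor $1/J_p$. This proves~\eqref{Kint}.

In the integral of~\eqref{Kop}, the sum over partitions turns $1/m!$ into the symmetry factor of the parents times those of the clusters. Applying~\eqref{Kint} to every cluster gives
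\begin{equation}\label{Kopint}
\langle j^{-1}\cK X\rangle=\langle X\rangle .
\end{equation}

\subsection{The subtracted cross section}

We define the subtracted integrand by
\begin{equation}\label{Rdef}
R=\cK^{-1}V=\cK^{-1}\trc\big[\bI\,\cG^{-1}U\big].
\end{equation}
Equations~\eqref{Kopint} and~\eqref{Vint} give the exact $d$-dimensional identity
\begin{equation}\label{identity}
\langle R\rangle=\langle j^{-1}\cK R\rangle=\langle j^{-1}V\rangle=\langle\mathring U\rangle .
\end{equation}
Every inserted parton costs a power of $\as$, so only multiplicities from $n$ to $n+k$ contribute through N$^k$LO.

\paragraph{Main result}
\emph{Under the assumptions of Section~\ref{sec:assume}, every perturbative coefficient of every $R_M$ is finite at $\e=0$ and absolutely integrable in four dimensions. For all $n$ and $k$, the cross section through N$^{\,k}$LO is}
\begin{equation}\label{master}
\sigma=\sum_{m=n}^{n+k}\frac1{m!}\sum_{\text{flavours}}\int\prod_{a=1}^m\frac{\dd^3q_a}{2E_a(2\pi)^3}\;\tr R_M\Big|_{\e=0}.
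\end{equation}

The absence of poles is manifest, since $R$ is built from finite remainders. In view of~\eqref{unfold} and~\eqref{identity}, it remains to prove integrability, which we do in Section~\ref{sec:proof}.

\subsection{Summary and observations}

Let $\cG_i$ and $\cK_i$ be the parts of $\cG$ and $\cK$ that add $i$ partons, and let us label towers by their multiplicity. The whole scheme is the pair of recursions
\begin{equation}\label{recursion}
\rho_m=U_m-\sum_{i=1}^{m-n}\cG_i\,\rho_{m-i},\qquad
R_m=\trc[\bI\rho_m]-\sum_{i=1}^{m-n}\cK_i\,R_{m-i}.
\end{equation}
With superscripts counting loops, the double-virtual, real-virtual and double-real integrands at NNLO are
\begin{align}
R_n^{(2)}={}&\trc\big[U_n^{(2)}+\bI^{(1)}U_n^{(1)}+\bI^{(2)}U_n^{(0)}\big],\\
R_{n+1}^{(1)}={}&\trc\big[U_{n+1}^{(1)}-\cG_1^{(0)}U_n^{(1)}-\cG_1^{(1)}U_n^{(0)}+\bI^{(1)}\rho_{n+1}^{(0)}\big]
-\cK_1^{(0)}R_n^{(1)}-\cK_1^{(1)}R_n^{(0)},\\
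R_{n+2}^{(0)}={}&\trc\big[U_{n+2}^{(0)}-\cG_1^{(0)}\rho_{n+1}^{(0)}-\cG_2^{(0)}U_n^{(0)}\big]
-\cK_1^{(0)}R_{n+1}^{(0)}-\cK_2^{(0)}R_n^{(0)} .
\end{align}
They hold for any number of quark lines. No mapping changes the direction of a surviving parton, so there are no spectators to choose and no analogue of the large-angle soft terms.

At N$^3$LO, the four integrands are $R_{n+i}^{(3-i)}$ with $i=0,\dots,3$. The three that contain real radiation need $\bI$ only through two loops, where it is known for any multiplicity. The one integrated quantity not supplied by Section~\ref{sec:explicit} is $\boldsymbol\Delta^{(3)}$ for $n\ge3$. It enters only through the finite term $\tr[\boldsymbol\Delta^{(3)}U_n^{(0)}]$.

\section{Cancellation of the infrared singularities}\label{sec:proof}

\subsection{Infrared limits and power counting}

We treat all hierarchies of energies and angles together, in units where $\tau=1$. A \emph{limit} is a sequence of configurations, with parameters $\lambda\to0$ and $\e\to0$, along which each of
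\begin{equation}\label{vars}
E_a,\qquad\theta_{ab},\qquad\pi-\theta_{ab}
\end{equation}
behaves as $\lambda^{\alpha+o(1)}$, with its own real exponent $\alpha$.

A quantity is \emph{small} if it is bounded by a positive power of $\lambda$, \emph{large} if its inverse is small, and \emph{of order one} if it equals $\lambda^{o(1)}$. We write $X\lesssim A$ for $|X|\le\lambda^{o(1)}A$. Logarithms and factors $\lambda^{\mathcal O(\e)}$ are thus ignored. The limit is \emph{singular} if some variable in~\eqref{vars} is not of order one. Two partons are \emph{collinear} if $\theta_{ab}$ is small, and \emph{opposite} if $\pi-\theta_{ab}$ is small. Opposite partons must be considered because of the auxiliary lines.

A logarithmically divergent integrand has the size of the \emph{majorant}
\begin{equation}\label{major}
A_M=\prod_{a\in M}E_a^{-2}\;\max_T\prod_{(ab)\in T}\theta_{ab}^{-2},
\end{equation}
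where $T$ runs over the spanning trees of $M$. Replacing $\theta_{ab}$ by $\sin\theta_{ab}$ defines $\tilde A_M\ge A_M$. Replacing $(E_a,\theta_{ab})$ by $(\omega_a,|y_a-y_b|)$ defines $A^{\rm LF}_M$. Appendix~\ref{app} establishes two facts:
\begin{itemize}
\item if $M$ contains two opposite partons, then $A_M/\tilde A_M$ is small;
\item if a parton of $c$ lies on the axis, then $A_c^{\rm LF}/A_{c\nb}$ is of order one.
\end{itemize}
Each quantity below is assigned a majorant, and products are assigned the product of the majorants. We write $X\simeq Y$, and call $X-Y$ \emph{negligible}, if $X-Y$ divided by the majorant is small.

\subsection{Factorization assumptions}\label{sec:assume}

We assume the following properties at each order in $\as$ and in every limit. For $W$, the total momentum is confined to a compact subset of the open forward cone.

\paragraph{(F1) Power counting}
The quantities $W_M$, $\bG_{s|h}$, $\bP_c$ and $\bI_M$ are finite at $\e=0$, continuous away from soft and collinear configurations, and bounded by their majorants:
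\begin{equation}
W_M\lesssim A_M,\qquad\bG_{s|h}\lesssim\frac{A_{hs}}{A_h},\qquad
\bP_c\lesssim\omega_c^2A_c^{\rm LF},\qquad\bI_M\lesssim1 .
\end{equation}
They are also \emph{stable}: they change by a negligible amount when the energies and the vectors $\vec n_a-\vec n_b$ change by small relative amounts.

\paragraph{(F2) Soft factorization}
If the energies in $s$ are small and those in $h$ and $t$ are of order one, then, whatever the angles,
\begin{equation}\label{F2}
W_{hs}\simeq\bG_{s|h}W_h,\qquad
\bG_{st|h}\simeq\bG_{s|ht}\,\bG_{t|h},\qquad
\bP_{hs}\simeq\bG_{s|h\nb}\,\bP_h .
\end{equation}
The kernels $\bP_c$ and $\bG_{s|h\nb}$ describe the inside of a collinear cluster, where $\omega_b$ and $2|y_a-y_b|$ are the energies and angles. They extend to all angles by boost invariance along the axis. For these kernels, (F1) and (F2) are accordingly read in the variables $(\omega,y)$.

\paragraph{(F3) Collinear factorization}
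Let all energies be of order one, with no parton collinear to an auxiliary line. Let $c$ be a maximal set of collinear partons. Its parent $p$ has energy $E_c$ and points along any member of $c$. Then
\begin{gather}
W_{cr}\simeq\bP_cW_{pr},\qquad\bP_{cr}\simeq\bP_c\bP_{pr},\qquad\bG_{ct|h}\simeq\bP_c\,\bG_{pt|h},\label{F3a}\\
\bG_{c_1t|c_2h}\simeq\bG_{c_1|c_2\nb}\;\bG_{t|ph}\qquad(c=c_1c_2,\ c_2\ne\emptyset),\label{F3b}\\
\bI_{cr}\simeq\bI_{c\nb}\,\bI_{p\nb}^{-1}\,\bI_{pr}.\label{F3c}
\end{gather}
The emitters in $\bG$ and the lines in $\bI$ may include an auxiliary line. The last two relations are needed only on states in which the cluster has the total colour of a parton. Operators labelled by $p$ act on that total colour.

\paragraph{(F4) Infrared safety}
The weight $F$ is bounded. It changes by a small amount when partons of small energy are removed, when collinear partons are merged, or when the momenta change by small relative amounts. H\"older-continuous functions of thrust or of the $C$-parameter are examples. Sharp cuts must be smoothed to fall within this class.

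\medskip
For limits with a single small parameter, (F2) and~\eqref{F3a} are the usual factorization formulae~\cite{CG1,CG2,Kosower,FS}, applied to amplitudes and to the kernels themselves~\cite{Magnea2}. Equation~\eqref{F3b} is colour coherence. Equation~\eqref{F3c} combines the factorization of soft functions for nearby lines~\cite{SCETplus} with that of $\bZ$~\cite{BN}. For the dipole terms in~\eqref{Iexp}, it follows directly from colour conservation. That all these relations hold uniformly in the remaining hierarchies is part of our assumption. The same independence of soft and collinear limits underlies the NNLO scheme of~\cite{nested}.

We also use the customary rules of dimensional regularization. Integrations may be interchanged, and we may set $d=4$ in an integral whose integrand has no poles and is uniformly power suppressed.

The objects of Section~\ref{sec:all} are finite sums of products of the quantities above, of momentum fractions and of damping factors. They inherit stability, provided that the vectors $\vec n_a+\vec n_b$ also change by small relative amounts.

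\subsection{Soft limits}\label{sec:soft}

Consider a limit with soft partons $s$ and hard partons $h$, as in (F2). Let $X$ be a tower that is bounded by its majorant and satisfies
\begin{equation}\label{softhyp}
X_{h's'}\simeq e^{-E_{s'}}\,\bG_{s'|h'}X_{h'}\qquad\text{for all }h'\subseteq h,\ \emptyset\ne s'\subseteq s,
\end{equation}
with $X_\emptyset=0$. We claim that $\rho=\cG^{-1}X$ satisfies
\begin{equation}\label{softres}
\rho_{h's'}\simeq0\qquad\text{for all such }h',s'.
\end{equation}

The majorants of successive soft kernels telescope, so $\rho$ obeys the same bound as $X$. We proceed by induction on the number of partons, dropping the primes and writing $M=hs$. By definition,
\begin{equation}
X_M=\rho_M+\sum_{\emptyset\ne t\subsetneq M}e^{-E_t}\,\bG_{t|M\setminus t}\,\rho_{M\setminus t}.
\end{equation}
If $t$ does not contain all of $s$, then $\rho_{M\setminus t}$ is negligible by induction. In the other terms $t=st'$, and by~\eqref{F2} they add up to
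\begin{equation}
e^{-E_s}\,\bG_{s|h}\sum_{t'\subsetneq h}e^{-E_{t'}}\,\bG_{t'|h\setminus t'}\,\rho_{h\setminus t'}
=e^{-E_s}\,\bG_{s|h}X_h\simeq X_M .
\end{equation}
This proves~\eqref{softres}.

We apply this result to $U$. If an energy is large, every term of $V_M$ either vanishes because of $w$ or is exponentially damped. Otherwise, (F2), (F4) and the smoothness of $w$ give~\eqref{softhyp}. Hence
\begin{equation}\label{Vsoft}
V_M\lesssim A_M,\qquad V_M\simeq0\quad\text{if any energy is small or large.}
\end{equation}

\subsection{Absence of spurious divergences}\label{sec:spurious}

Let $\bK_c^a$ be the term of~\eqref{Kdef} with marked parton $a$. Suppose that $f$ is stable and obeys $f\lesssim\omega^{-2}A'$, where $\omega$ is the parent energy and $A'$ is independent of it. Suppose also that $f$ is negligible when $\omega$ is small or large. We claim that
\begin{equation}\label{Kbound}
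\bK_c^af\lesssim A_{c\nb}\,A',
\end{equation}
and that $\bK_c^af$ is negligible if any parton of $c$ has a small or large energy or is opposite to $a$.

Each term of $\bK_c^af$ is $\bI_{c\nb}$ times a chain of damped soft kernels acting on $B^a_{c_0}$, where $a\in c_0\subseteq c$. The majorants telescope to $A_c^{\rm LF}A'$, which proves~\eqref{Kbound}. For the second claim we go through four cases. In each, we assume that the previous ones do not apply.
\begin{enumerate}
\item \emph{$\omega_a$ is small.} In each term, either $\omega_{c_0}$ is small and $f$ is negligible, or the weight $\omega_a/\omega_{c_0}$ is small.

\item \emph{Some $\omega_b$ is large.} If $b\in c_0$, then $f$ is negligible. Otherwise the term contains $e^{-E_b}\le e^{-\omega_b}$.

\item \emph{Some $E_b$ is large.} Now $\omega_a$ and every $\omega_{c_0}$ are of order one, and $\omega_by_b^2$ is large. If $b\in c_0$, then~\eqref{LF} gives $q_{c_0}^2\ge s_{ab}=4\omega_a\omega_by_b^2$. Otherwise the term contains $e^{-E_b}$. In both cases it is exponentially damped.

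\item \emph{Some $\omega_b$ is small.} Since no energy is large, this includes the partons of small energy and those opposite to $a$. Let $s$ be the set of partons with small $\omega_b$, and let $h=c\setminus s$, so that $a\in h$. The quantity $\omega_b|y_b|\le\sqrt{\omega_bE_b}$ is small for $b\in s$, and at most of order one for $b\in h$. For $a\in h'\subseteq h$ and $s'\subseteq s$, equation~\eqref{mass} therefore gives
\begin{equation}
\frac{q_{h's'}^2}{4\omega_{h's'}}=\frac{q_{h'}^2}{4\omega_{h'}}+E_{s'}+\text{small}.
\end{equation}
Removing $s'$ changes $z_a$ and the parent energy by small relative amounts. By~\eqref{F2} and stability, $B^a$ thus satisfies~\eqref{softhyp} in light-front variables. For $a\notin h'$, both sides of~\eqref{softhyp} vanish. Equation~\eqref{softres} now gives $\bK_c^af\simeq0$.
\end{enumerate}

\subsection{Collinear limits}\label{sec:coll}

Consider a limit in which all energies are of order one and no partons are opposite. Let $c$ be a maximal collinear set, and let $r$ contain the other partons. Suppose that a stable tower $X$, bounded by its majorant, satisfies
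\begin{equation}\label{collhyp}
X_{c'r'}\simeq\bP_{c'}X_{pr'}\qquad\text{for all }\emptyset\ne c'\subseteq c,\ r'\subseteq r .
\end{equation}
In this subsection, $\bP_{c'}$ includes the evaluation of the parent at energy $E_{c'}$. We claim that
\begin{equation}\label{collres}
(\cS X)_{cr}\simeq\bK_c\,(\cS X)_{pr}.
\end{equation}

\paragraph{Factorization of the soft subtraction}
We define colour-conserving maps $\bH_{c'}$ recursively by
\begin{equation}\label{Hdef}
\sum_{t\subsetneq c'}e^{-E_t}\,\bG_{t|(c'\setminus t)\nb}\,\bH_{c'\setminus t}=\bP_{c'} .
\end{equation}
We show by induction on the number of partons that $\rho=\cG^{-1}X$ obeys
\begin{equation}\label{rhocoll}
\rho_{c'r'}\simeq\bH_{c'}\,\rho_{pr'} .
\end{equation}
Drop the primes, and substitute the right-hand side of~\eqref{rhocoll} in every term of $(\cG\rho)_{cr}$ in which $\rho$ contains a parton of $c$. Split the emitted set into $c_1\subseteq c$ and $t\subseteq r$.

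For $c_1\ne c$ we use~\eqref{F3b}. The kernel that emits $t$ depends only on the direction and total colour of the cluster, so it commutes with $\bH$. The sum over $c_1$ is then given by~\eqref{Hdef}. For $c_1=c$ we use the last relation in~\eqref{F3a}. The total is
\begin{equation}
\bP_c\sum_{t\subseteq r}\Big[e^{-E_t}\,\bG_{t|p(r\setminus t)}\,\rho_{p(r\setminus t)}
+e^{-E_{pt}}\,\bG_{pt|r\setminus t}\,\rho_{r\setminus t}\Big]=\bP_cX_{pr}\simeq X_{cr}.
\end{equation}
The substitution has therefore changed $(\cG\rho)_{cr}=X_{cr}$ by a negligible amount. By induction, the same is true separately of each term with a non-empty emitted set. It must then be true of the remaining term, which is the statement~\eqref{rhocoll}.

\paragraph{Colour trace}
We multiply~\eqref{rhocoll} by $\bI_{cr}$ and use~\eqref{F3c}. The ratio $\bI_{pr}/\bI_{p\nb}$ acts on the total colour of the cluster and is independent of the parent energy, so it passes through $\bH_c$. By Schur's lemma, tracing $\bI_{c\nb}\bH_c$ over the colours of $c$ gives a multiple of the trace over the colour of $p$. The multiple can be evaluated on $\Pi_{p\nb}$, so that
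\begin{equation}\label{colltrace}
(\cS X)_{cr}\simeq\trc\Big[\bI_{c\nb}\,\bH_c\Big(\Pi_{p\nb}\frac{(\cS X)_{pr}}{\bI_{p\nb}}\Big)\Big].
\end{equation}

Compare this with~\eqref{Kdef}. By stability, the axes $\vec n_a$ with $a\in c$ may be replaced by a common one, and $\omega_b$ by $E_b$. The exponential in~\eqref{Bdef} differs from one by a small amount. For each subset $c_0$, the weights of $B^a_{c_0}$ with $a\in c_0$ add up to one. Hence $\bK_c(\cS X)_{pr}$ also reduces to the right-hand side of~\eqref{colltrace}, which proves~\eqref{collres}.

\paragraph{Two applications}
The tower $U$ satisfies~\eqref{collhyp} by~\eqref{F3a} and (F4). Therefore
\begin{equation}\label{Vcoll}
V_{cr}\simeq\bK_cV_{pr}.
\end{equation}
Next, let $cr$ be a cluster, and consider the towers $B^a[f]$ for a stable $f$ bounded by its majorant. For $a\in r$, each of them satisfies~\eqref{collhyp} by~\eqref{F3a}. For $a\in c$, we pass to a common axis and sum over $a$. The weights add up to $z_p$, so that $\sum_{a\in c}B^a_{c'r'}\simeq\bP_{c'}B^p_{pr'}$. This is~\eqref{collhyp} with the parent marked. Adding the results~\eqref{collres} for the two cases gives
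\begin{equation}\label{Kcoll}
\bK_{cr}f\simeq\bK_c\,\bK_{pr}f .
\end{equation}

\subsection{Integrability of the subtracted cross section}

We now measure negligibility against $\tilde A_M$. We prove by induction on $|M|$ that
\begin{equation}\label{goal}
R_M\lesssim\tilde A_M\ \text{ in every limit},\qquad R_M\simeq0\ \text{ in every singular limit}.
\end{equation}
The statement is trivial for $|M|<n$, where $R_M=0$. The recursion reads
\begin{equation}\label{Rrec}
R_M=V_M-{\sum_\pi}'\,\bK_\pi R_\pi,
\end{equation}
where the prime excludes the partition into single partons.

\paragraph{Individual counterterms}
Fix $\pi$, and a marked parton in each cluster. By induction, Section~\ref{sec:spurious} applies to each cluster in turn. The term is bounded by $\prod_aE_a^{-2}$ times a product of inverse squared lengths over a spanning tree $T$ of $M$.

The tree $T$ joins the marked partons by edges of length $\sin\theta$. Within a cluster with marked parton $a$, we evaluate $A_{c\nb}$ by~\eqref{insertion}, placing $\nb$ and $a$ first. Each further parton $b$ is then joined either to an earlier member of its cluster, with length $\theta$, or to $\nb$. We count the latter as an edge $(ab)$ of length $\pi-\theta_{ab}$. All lengths are at least $\sin\theta$, so the term is $\lesssim\tilde A_M$. Together with~\eqref{Vsoft}, this proves the first part of~\eqref{goal}.

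Suppose that the term is not negligible. By Section~\ref{sec:spurious}, all energies are of order one, and no parton is opposite to the marked parton of its cluster. By induction, no two marked partons are collinear or opposite. Every edge of $T$ with small length therefore joins collinear partons in the same cluster.

Now take any pair $(b,b')$ with small $\sin\theta_{bb'}$. Suppose that the path between them in $T$ contained an edge of length of order one. Exchanging that edge for $(bb')$ would increase the tree product by a large factor, and the term would be negligible against $\tilde A_M$. All edges on the path are therefore short. We conclude:
\begin{quote}
\emph{A term of the sum in~\eqref{Rrec} is negligible unless all energies are of order one, no partons are opposite, and every collinear pair lies within one cluster of $\pi$.}
\end{quote}

\paragraph{Cancellation}
If some energy is small or large, or two partons are opposite, every term of the sum is negligible. So is $V_M$, by~\eqref{Vsoft} and, for opposite partons, by the smallness of $A_M/\tilde A_M$.

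In any other singular limit there is a maximal collinear set $c$ with $|c|\ge2$. Write $M=cr$. Only partitions $\pi$ in which $c$ lies within one cluster contribute. Replacing $c$ by $p$ maps these one-to-one onto all partitions $\pi'$ of $pr$, including the partition into single partons. By~\eqref{Kcoll} and~\eqref{Vcoll},
\begin{equation}
{\sum_\pi}'\,\bK_\pi R_\pi\simeq\bK_c\sum_{\pi'}\bK_{\pi'}R_{\pi'}=\bK_cV_{pr}\simeq V_M .
\end{equation}
Hence $R_M\simeq0$, which completes the induction.

\paragraph{Uniform bound}
Let $\lambda_M$ be the smallest of all $E_a$, $1/E_a$ and $\sin\theta_{ab}$. There is a $\delta>0$ such that
\begin{equation}\label{uniform}
|R_M|\le\lambda_M^{\delta}\,\tilde A_M\qquad\text{whenever }\lambda_M<\delta\text{ and }|\e|<\delta .
\end{equation}
Otherwise we could choose a violating configuration for each $\delta=1/i$, with $i=2,3,\dots$. With $\lambda=\lambda_M$, the exponents of the variables~\eqref{vars} are bounded, so they converge along a subsequence. That subsequence would be a singular limit in which $R_M$ is not negligible, contradicting~\eqref{goal}.

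For each spanning tree in $\tilde A_M$, we distribute the factor $\lambda_M^\delta$ over the $m$ energies and the $m-1$ edges. With $\delta'=\delta/(2m)$, integrating from the leaves of the tree inwards gives a product of the convergent integrals
\begin{equation}
\int_0^\infty\frac{\dd E}E\,\min(E,1/E)^{\delta'}\qquad\text{and}\qquad\int\frac{\dd\Omega}{(\sin\theta)^{2-\delta'}} .
\end{equation}
The remaining region $\lambda_M\ge\delta$ is compact, and $R_M$ is bounded on it. Thus $R_M$ is absolutely integrable, with a power suppression that is uniform near $\e=0$. We may set $d=4$ in~\eqref{identity}, which proves~\eqref{master}.

\section{Conclusions and outlook}\label{sec:conc}

We have constructed a local subtraction scheme for massless final states at any multiplicity and any perturbative order. The subtraction terms follow from the two recursions~\eqref{recursion} and retain all colour and spin correlations. Under the assumptions of Section~\ref{sec:assume}, we proved that they cancel every soft and collinear singularity, however the limits are nested.

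Two choices make this possible. Releasing momentum conservation lets soft partons be inserted without recoil, so that their integral is the threshold soft function. Aligning each parent with a daughter, weighted by its momentum fraction, keeps all directions fixed while the integral remains the inclusive jet function. The iterated counterterms then never have to be integrated separately.

Three tasks remain. At N$^3$LO with three or more jets, the finite function $\boldsymbol\Delta^{(3)}$ defined by~\eqref{Iexp} has to be evaluated. The numerical efficiency has to be assessed, since the number of counterterms grows combinatorially and absolute convergence does not ensure a small variance. Finally, hadron collisions need a different treatment of momentum conservation and, at higher orders, must account for the violation of strict collinear factorization~\cite{CdFR}.

\appendix
\section{Properties of the majorants}\label{app}

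Let $d_{ab}$ be any of the distances $\theta_{ab}$, $\sin\theta_{ab}$ or $|y_a-y_b|$. For any ordering of $m$ partons we have, up to a factor of order one,
\begin{equation}\label{insertion}
\max_T\prod_{(ab)\in T}d_{ab}^{-2}\;\sim\;\prod_{b=2}^m\Big(\min_{a<b}d_{ab}\Big)^{-2}.
\end{equation}
Indeed, by the triangle inequality, $d_{ab}\lesssim\lambda^\beta$ is an equivalence relation for each real $\beta$. If it has $N_\beta$ classes, a spanning tree has at most $m-N_\beta$ edges within classes. The tree that joins each parton to its nearest predecessor attains this number for every $\beta$. It therefore maximizes the sum of the exponents of the edge lengths, which proves~\eqref{insertion}.

If two partons are opposite, we place them first in the ordering. The first factor in~\eqref{insertion} is then of order one for $A_M$ and large for $\tilde A_M$. Every other factor is at least as large for $\tilde A_M$ as for $A_M$. Hence $A_M/\tilde A_M$ is small.

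Now let $a\in c$ lie on the axis, so that $y_a=0$. We order the directions as $\nb$, then $a$, then the other partons by increasing $|y_b|$. Stereographic projection gives
\begin{equation}
\sin\frac{\theta_{bb'}}2=\frac{|y_b-y_{b'}|}{\sqrt{(1+y_b^2)(1+y_{b'}^2)}},\qquad
\sin\frac{\theta_{b\nb}}2=\frac1{\sqrt{1+y_b^2}} .
\end{equation}
For $b\ne a$, let $u_b\le|y_b|$ be the distance in the plane from $y_b$ to its nearest predecessor. For all predecessors of $b$, including $\nb$, the expressions above are at least $u_b/(1+y_b^2)$.

This bound is attained up to a constant. If $|y_b|\le1$ or $u_b\le|y_b|/2$, it is attained by the nearest predecessor in the plane, and otherwise by $\nb$. Since $E_b=\omega_b(1+y_b^2)$, the product of $E_b$ and the smallest angle to a predecessor is comparable to $\omega_bu_b$. By~\eqref{insertion}, $A_c^{\rm LF}/A_{c\nb}$ is of order one.

\end{document}
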